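\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\H{\mathrm{H}}
\def\P{\mathrm{P}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\calF{\mathcal{F}}
\def\calV{\mathcal{V}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calX{\mathcal{X}}
\def\fC{\mathfrak{C}}
\def\fE{\mathfrak{E}}
\def\fG{\mathfrak{G}}
\def\ue{{\underline{e}}}
\def\gr{\mathrm{gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Top}{Top}
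\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\at}{at}

\title{Kac polynomials and the singular fibres of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schiffmann and Vasserot proved the purity conjecture of Hausel and Rodriguez-Villegas. In Dolbeault form, it computes the perverse filtration on the top cohomology of one fibre of the Hitchin map, the global nilpotent cone. We prove such a formula for every fibre of the integrable systems of one-dimensional sheaves on symplectic surfaces, including the Hitchin systems and the compact Beauville--Mukai systems. Over a curve $\sum m_iC_i$, with arbitrary multiplicities and singularities, the answer is the Kac polynomial of the dual quiver for the dimension vector $m$. We also determine the pure part of the cohomology ring of the fibre. For indivisible $m$ it is the cohomology ring of a quiver variety. The proof has two new ingredients: an interpretation of Hua's formula as a count of irreducible components, and a form of Bott's vanishing theorem which holds for any projective Lagrangian fibration with smooth base.
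\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=====================================================================
\section{Introduction}
%=====================================================================

\subsection{The purity theorem for singular fibres}
We work over $\C$, and cohomology has rational coefficients unless stated otherwise. Let $S$ be a smooth surface with trivial canonical bundle, open in a smooth projective surface with an ample divisor $H$. Let
$$D=\sum_{i\in I}m_iC_i,\qquad m_i>0,$$
where the $C_i\subset S$ are distinct integral projective curves. The \emph{dual quiver} $Q$ has vertex set $I$, with $p_a(C_i)$ loops at $i$ and $C_i\cdot C_j$ arrows joining $i$ and $j\neq i$. Its Kac polynomial $A_{Q,m}(q)$ counts the absolutely indecomposable representations of dimension $m$ over $\mathbb F_q$. Put $N=1+D^2/2$.

For $\chi$ prime to $H\cdot D$, let $M(\chi)$ be the moduli space of stable one-dimensional sheaves on $S$ of Euler characteristic $\chi$ whose support is proper and has the class of $D$. It is smooth and symplectic of dimension $2N$, see \cite{Mukai,BD,D24}. The Fitting support is a projective morphism
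$$h\colon M(\chi)\to\Div(S)$$
to the scheme of proper effective divisors. We write $M_D(\chi)=h^{-1}(D)$. For $S$ a K3 or abelian surface, $h$ is the Beauville--Mukai system. For $S=T^*C$ it is the Hitchin system of the curve $C$. The perverse filtration of the fibre is
$$\P_j\H^*(M_D(\chi))=\mathrm{Im}\Big(\H^*\big(({}^p\tau_{\leqslant j+N}Rh_*\Q)_D\big)\to\H^*(M_D(\chi))\Big).$$

When $S=T^*C$ and $D=rC$, with $C$ of genus $g\geqslant2$, the fibre is the global nilpotent cone and $Q$ has one vertex and $g$ loops. By the P=W theorem \cite{MS,HMMS}, the space $\bigoplus_k\P_k\H^{2k}$ is then the pure part of the cohomology of a twisted character variety. Hausel and Rodriguez-Villegas \cite{HRV} conjectured that its graded dimension is given by $A_{Q,r}$, and Schiffmann and Vasserot \cite{SV} proved this. A general fibre has no such description in terms of a character variety, and its cohomology is usually not pure. Our main result is that the formula holds all the same.

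Let $\Lambda$ be the graded ring of rational polynomials in variables $t_{i,a}$, with $i\in I$ and $1\leqslant a\leqslant m_i$, which are invariant under $\mathfrak S_m=\prod_i\mathfrak S_{m_i}$ and under the simultaneous translation of all variables. Restricting a universal sheaf to small discs transverse to the curves $C_i$ gives vector bundles $\calV_i$ of rank $m_i$. Their Chern roots define a ring homomorphism
$$\kappa\colon\Lambda\to\H^*(M_D(1)).$$

\begin{theorem}\label{thm:main}
Assume that $\H^0(D,\O_D)=\C$ and that $D$ is a limit of integral curves in $S$. Put $M_D=M_D(1)$.
\begin{enumerate}[label=$\mathrm{(\alph*)}$,leftmargin=8mm]
\item We have
$$\sum_\ell\dim\gr^\P_{N+\ell}\H^{2N}(M_D)\,q^\ell=A_{Q,m}(q),\qquad
\sum_k\dim\P_k\H^{2k}(M_D)\,q^k=q^NA_{Q,m}(q^{-1}).$$
\item The image of $\kappa$ is $\bigoplus_k\P_k\H^{2k}(M_D)$. Its kernel is the ideal $J_{Q,m}$ of \eqref{eq:J}, which depends only on $Q$ and $m$.
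\end{enumerate}
\end{theorem}

The hypothesis ensures that $h$ is a Lagrangian fibration with smooth base near $D$. It holds for every spectral curve over a curve of genus at least two. It also holds for every member of a base point free linear system of positive self-intersection on a K3 or abelian surface.

\begin{example}\hfill
\begin{enumerate}[label=(\alph*),leftmargin=8mm]
\item If $D$ is a fibre of an elliptic K3 surface, then $Q$ is of affine type, $m$ is the minimal imaginary root, and $A_{Q,m}=q+|I|-1$. So Theorem~\ref{thm:main} extends to all dimensions the relation between Kodaira fibres and affine root systems.
\item If $D$ is reduced, then $A_{Q,m}$ is the specialization $T_Q(1,q)$ of the Tutte polynomial.
\item Let $D=3C$, with $C$ any integral curve of arithmetic genus $2$ on a K3 surface. Then $A_{Q,m}=q^{10}+q^8+q^7+q^6+q^5+q^4$. The fibre has six components, and its top cohomology has perversities $20,18,17,16,15,14$.
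\end{enumerate}
\end{example}

\subsection{Main ideas of the proof}
We borrow the overall strategy from \cite{SV}. One bounds each coefficient from below by restricting tautological classes to a quiver variety, and one computes the sum of the coefficients separately. In \cite{SV} the sum comes from the point count of the Hitchin moduli space \cite{S,Mellit}, and the perversity of the tautological classes comes from the P=C theorem. Both are global results about Higgs bundles. We replace them by local ones, and the proof uses neither P=W nor BPS sheaves.

\medskip\noindent\textit{Step $1$.} We count irreducible components, with no hypothesis on $D$.

\begin{theorem}\label{thm:components}
For any $D$ and any $\chi$ prime to $H\cdot D$, the variety $M_D(\chi)$ has exactly $A_{Q,m}(1)$ irreducible components, all of dimension $N$.
\end{theorem}

To do this we replace stability by a positivity condition. The generating series of the top-dimensional components of the stack of positive sheaves turns out to be, term by term, the sum over partitions in Hua's formula for Kac polynomials.

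\medskip\noindent\textit{Step $2$.} We show that $\kappa(\Lambda_k)\subset\P_k\H^{2k}$. This follows from a general statement, analogous to Bott's vanishing theorem for foliations \cite{Bott}. It is valid at singular fibres of any kind.

\begin{theorem}\label{thm:bott}
Let $h\colon X\to B$ be a projective Lagrangian fibration between smooth varieties, and let $U\subset B$ be a coordinate ball around a point $b$. Let $E$ be a holomorphic principal bundle with reductive structure group on $X_U=h^{-1}(U)$. Assume that the Hamiltonian vector fields of the coordinates of $U$ lift to invariant holomorphic vector fields on $E$. Then the rational characteristic classes of $E$ of degree $2k$ restrict to elements of $\P_k\H^{2k}(X_b)$.
\end{theorem}

\noindent\textit{Step $3$.} We show that $\kappa$ has large rank. If $m$ is divisible, the quiver variety of dimension $m$ is singular, and we cannot use it directly. We take instead a framed quiver variety, and map a subvariety of its core to $M_D$ by a Hecke modification. The Euler class cutting out this subvariety is a factor of the Vandermonde determinant. This leads to the sign-isotypic description of Kac polynomials in \cite{HLRV}.

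\subsection{Some corollaries}

\begin{corollary}\label{cor:chi}
Let $S$ be a K3 surface, an abelian surface, or the cotangent bundle of a curve of genus at least two. Then Theorem~\ref{thm:main}(a) holds for $M_D(\chi)$ for all $\chi$ prime to $H\cdot D$.
\end{corollary}

\begin{proof}
The perverse cohomology sheaves of $Rh_*\Q$ do not depend on $\chi$. This is proved in \cite{DHKSV} for projective $S$ and in \cite{KK} for $T^*C$.
\end{proof}

For $D=rC\subset T^*C$, the scaling of the Higgs field identifies the cohomology of $M(\chi)$ with that of $M_D(\chi)$, together with the perverse filtrations. So Corollary~\ref{cor:chi} and P=W give back the main theorem of \cite{SV}.

\begin{corollary}\label{cor:ring}
In the setting of Theorem~\ref{thm:main}, assume that $m$ is indivisible. Then the ring $\bigoplus_k\P_k\H^{2k}(M_D)$ is isomorphic to the cohomology ring of the quiver variety of $(Q,m)$ with generic parameter.
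\end{corollary}

\subsection{Relation to earlier work}
For integral $D$, Theorem~\ref{thm:components} is the irreducibility theorem of \cite{AIK}. For reduced $D$ it is the count of components by spanning trees \cite{OS,MRV}. The cohomology of the fibres over reduced curves, and its relation to matroids and hypertoric varieties, is studied in \cite{MSV,DMS}. For the nilpotent cone see \cite{Laumon,S,Bozec,BMS}. We take from these papers the use of Jordan types, and from \cite{S,MoS} the idea of replacing stability by positivity. Other non-reduced fibres have been described in particular cases: see \cite{Hellmann} for double curves of genus two, and \cite{CKLR,Crystals} for configurations of rational curves of affine or finite ADE type. The perversity of global tautological classes is computed in \cite{dCMS,MS,HMMS}. The bundles $\calV_i$ are in general defined only near one fibre.

Our results concern the top cohomology and the pure part. We do not compute the perverse filtration in the other degrees.

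\subsection{Plan of the paper}
Sections 2 and 3 contain the proof of Theorem~\ref{thm:components} and the basic properties of the bundles $\calV_i$. Theorem~\ref{thm:bott} is proved in \S4, and the rank of $\kappa$ is bounded in \S5. These results are combined in \S6.

%=====================================================================
\section{Sheaves on multiple curves and Hua's formula.}
%=====================================================================

In this section $m$ varies in $\N^I$. Put $D_m=\sum m_iC_i$ and $\delta(m)=D_m^2/2$. By adjunction, the Euler form of $Q$ satisfies
$$\langle m,m\rangle=\chi(\O_{D_m})=-\delta(m).$$
Pure sheaves are pure of dimension one. Let $\fC(m)$ be the stack of pure sheaves with fundamental cycle $D_m$. We will see that $\dim\fC(m)\leqslant\delta(m)$. For a constructible subset $\mathfrak Z\subset\fC(m)$, let $\Top(\mathfrak Z)$ be the set of irreducible components of dimension $\delta(m)$ of its closure.

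\subsection{Jordan types}
A \emph{Jordan type} of size $m$ is a sequence $\ue=(e_1\geqslant\cdots\geqslant e_s)$ of nonzero elements of $\N^I$, decreasing in each coordinate, with sum $m$. We put $e_k=0$ for $k>s$, and
$$F_\ue=\bigoplus_k\O_{D_{e_k}}.$$
A sheaf has type $\ue$ if it is isomorphic to $F_\ue$ away from finitely many points. The local ring of $S$ at the generic point of $C_i$ is a discrete valuation ring. Hence $\fC(m)$ is the disjoint union of the constructible subsets $\fC_\ue$ of pure sheaves of type $\ue$.

We argue by induction on $s$, with the notation
$$E=D_{e_1},\qquad\ue'=(e_2,\dots,e_s),\qquad m'=m-e_1 .$$
Every sheaf in $\fC_\ue$ is an $\O_E$-module. Let $\fG$ be the constructible set of all $\O_E$-modules of type $\ue'$, not necessarily pure. Let $\Pi$ be the set of tuples $\pi=(\pi_i)_{i\in I}$ of partitions such that the parts of $\pi_i$ are at most $e_{1,i}-e_{2,i}$.

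\begin{lemma}\label{lem:torsion}
Assume that $\dim\fC_{\ue'}\leqslant\delta(m')$. Then $\dim\fG\leqslant\delta(m')$, and the components of this dimension are indexed by the pairs $(Z',\pi)\in\Top(\fC_{\ue'})\times\Pi$. The component $\fG(Z',\pi)$ is the closure of the set of all extensions
$$0\to T\to G\to F'\to0,$$
where $F'\in Z'$, and where $T$ has one summand $\O/(u,y^n)$ for each part $n$ of each $\pi_i$. These summands lie at distinct smooth points of $E_{\mathrm{red}}$, and $(u,y)$ are local coordinates there with $C_i=\{y=0\}$.
\end{lemma}

\begin{proof}
Consider first all $\O_S$-modules $G$ of type $\ue'$ whose zero-dimensional torsion $T$ is set-theoretically supported on $E$. Put $F'=G/T$. We have $\chi(F',T)=0$ and $\Ext^2_S(F',T)=\Hom(T,F')^\vee=0$. So these sheaves form a vector bundle stack of rank $0$ over the pairs $(F',T)$.

The variety of pairs of commuting nilpotent $n\times n$ matrices is irreducible of dimension $n^2-1$, see \cite{Bar}. Hence the sheaves of length $n$ supported at a given point form an irreducible stack of dimension $-1$, whose general member is curvilinear. It follows that the sheaves $T$ form a stack of dimension $0$. Its components of dimension $0$ are indexed by all tuples of partitions $(\pi_i)$ with $C_i\subset E$, and their general members are as in the statement.

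It remains to impose the closed condition that $G$ be an $\O_E$-module. For general $T$, the sheaf $F'$ is isomorphic to $\bigoplus_{k\geqslant2}\O/(y^{e_{k,i}})$ near a summand $\O/(u,y^n)$ of $T$. Then $G$ is obtained by adjoining to $T$ generators $g_k$, for those $k\geqslant 2$ with $e_{k,i}>0$, such that $y^{e_{k,i}}g_k$ is a general element of $\O/(u,y^n)$. This module is killed by $y^{e_{1,i}}$ if and only if $n\leqslant e_{1,i}-e_{2,i}$.
\end{proof}

\subsection{Framings}
Fix a line bundle $L$ on $E$. Let $\fE$ be the stack of extensions of $\O_E$-modules
\begin{equation}\label{eq:framing}
0\to L\to F\to G\to0,\qquad G\in\fG .
\end{equation}
The curve $E$ is Gorenstein, with $\omega_E=\O_E(E)$. Hence
\begin{equation}\label{eq:serre}
\Ext^j_E(G,L)=\H^{1-j}(E,G\otimes L^{-1}\otimes\omega_E)^\vee ,
\end{equation}
and \eqref{eq:framing} splits locally wherever $G$ is pure. In particular $F$ has type $\ue$. By \eqref{eq:serre}, the map $\fE\to\fG$ is a vector bundle stack of rank
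$$\chi(G\otimes L^{-1})+E\cdot D_{m'}=\chi(F\otimes L^{-1})+\delta(m)-\delta(m').$$
Let $\fE(Z',\pi)$ be the preimage of $\fG(Z',\pi)$. It is irreducible, and
\begin{equation}\label{eq:dimE}
\dim\fE(Z',\pi)=\delta(m)+\chi(F\otimes L^{-1}).
\end{equation}

\begin{lemma}\label{lem:dim}
We have $\dim\fC_\ue\leqslant\delta(m)$. Let $Z\in\Top(\fC_\ue)$ and let $L$ be sufficiently negative. Then there is a pair $(Z',\pi)$ such that a dense open subset of $\fE(Z',\pi)$ dominates $Z$.
\end{lemma}

\begin{proof}
We use induction on $s$. On a subset of $\fC_\ue$ of finite type, we may assume that $F\otimes L^{-1}$ is globally generated and has no $\H^1$. A general map $L\to F$ is then a split injection at the generic points of $E$. So it is injective, with cokernel in $\fG$. Over this subset, the map $\fE\to\fC_\ue$ is therefore surjective with fibres of dimension $\chi(F\otimes L^{-1})$. Now apply Lemma~\ref{lem:torsion}.
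\end{proof}

\subsection{Degrees}
For a torsion-free sheaf $G$ on $C_i$ put $\deg G=\chi(G)-\mathrm{rk}(G)\chi(\O_{C_i})$. Let $F\in\fC_\ue$. Let $K_{i,j}(F)$ be the kernel of the map from $F$ to the generic stalk of $F|_{jC_i}$. For $j\geqslant1$ set
$$G_{i,j}(F)=\big(K_{i,j-1}(F)/K_{i,j}(F)\big)\otimes\O((j-1)C_i),\qquad d_{i,j}(F)=\deg G_{i,j}(F).$$
The sheaf $G_{i,j}(F)$ is torsion-free on $C_i$, of rank $r_{i,j}=\#\{k\,;\,e_{k,i}\geqslant j\}$. Multiplication by the equation of $C_i$ gives generically surjective maps
\begin{equation}\label{eq:chain}
F\to G_{i,1}(F)\to G_{i,2}(F)\to\cdots .
\end{equation}
For $Z\in\Top(\fC_\ue)$, let $d(Z)=(d_{i,j}(Z))$ be the generic value of these degrees.

\begin{lemma}\label{lem:degrees}
Assume that the general member $F$ of $\fE(Z',\pi)$ is pure. Then, for $1\leqslant j\leqslant e_{1,i}$,
\begin{equation}\label{eq:degrees}
d_{i,j}(F)=d_{i,j}(Z')+\deg(L|_{C_i})+\#\{\text{parts $n$ of }\pi_i\,;\,n>e_{1,i}-j\}.
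\end{equation}
\end{lemma}

\begin{proof}
Let $F_1\subset F$ be the preimage of $T$. The sequence $0\to F_1\to F\to F'\to0$ splits locally away from the support of $T$. Hence $K_{i,j}(F_1)=F_1\cap K_{i,j}(F)$, and $K_{i,j}(F)\to K_{i,j}(F')$ is surjective away from this support. It is also surjective at the points of the support. Indeed, there we have $K_{i,j}(F')=y^jF'$ if the point lies on $C_i$, and $K_{i,j}(F)=F$ if it does not. Thus $d_{i,j}(F)=d_{i,j}(F_1)+d_{i,j}(F')$.

We have $G_{i,j}(L)=L|_{C_i}$. Near a summand $\O/(u,y^n)$ of $T$, the pure sheaf $F_1$ lies between $L$ and $u^{-1}L$. So it equals $L+u^{-1}y^{e_{1,i}-n}L$. This summand therefore adds $1$ to $d_{i,j}$ if $j>e_{1,i}-n$, and $0$ otherwise.
\end{proof}

\begin{corollary}\label{cor:injective}
The map $d$ is injective on $\Top(\fC_\ue)$. The sheaves in $Z\in\Top(\fC_\ue)$ have Euler characteristic $\sum_k\langle e_k,e_k\rangle+\sum_{i,j}d_{i,j}(Z)$.
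\end{corollary}

\begin{proof}
In \eqref{eq:degrees}, the last term vanishes for $j\leqslant e_{2,i}$ and the first one vanishes for $j>e_{2,i}$. So, once $L$ is fixed, $d(F)$ determines $d(Z')$ and $\pi$. Given two components, we may use the same $L$ for both in Lemma~\ref{lem:dim}. Injectivity follows by induction. So does the second claim, because $\chi(F)=\chi(L)+\chi(T)+\chi(F')$.
\end{proof}

Let $\mathcal D_\ue$ be the monoid of tuples of nonnegative integers $(d_{i,j})$, with $1\leqslant j\leqslant e_{1,i}$, such that $d_{i,j}\leqslant d_{i,j+1}$ whenever $r_{i,j}=r_{i,j+1}$. It is freely generated by the indicator functions $\varepsilon_{i,a}$ of the sets $\{(i,j)\,;\,j\geqslant a,\ r_{i,j}=r_{i,a}\}$, for $1\leqslant a\leqslant e_{1,i}$.

\begin{lemma}\label{lem:modify}
Let $Z\in\Top(\fC_\ue)$ and $1\leqslant a\leqslant e_{1,i}$. There is $Z^+\in\Top(\fC_\ue)$ with $d(Z^+)=d(Z)+\varepsilon_{i,a}$, such that every $F$ in a dense subset of $Z$ is contained with finite colength in some $F^+\in Z^+$.
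\end{lemma}

\begin{proof}
Choose $L$ and $(Z',\pi)$ as in Lemma~\ref{lem:dim}. We consider extensions \eqref{eq:framing} in $\fE(Z',\pi)$ such that $F$ is pure and $\H^1(F\otimes L^{-1})=0$. For a dense set of them we construct an inclusion $G\subset G^+$ of finite colength.

If $a>e_{2,i}$, put $n=e_{1,i}-a+1$ and $G^+=G\oplus\O/(u,y^n)$, at a new general point of $C_i$. Then $G^+\in\fG(Z',\pi^+)$, where $\pi^+$ is obtained by adding the part $n$ to $\pi_i$.

If $a\leqslant e_{2,i}$, induction gives a component $Z'^+$ and, for a dense set of $F'$, an inclusion $F'\subset F'^+$. For general $T$, the supports of $T$ and $F'^+/F'$ are disjoint. Let $G^+$ agree with $F'^+$ away from the first support and with $G$ away from the second. Then $G^+\in\fG(Z'^+,\pi)$.

By \eqref{eq:serre}, the map $\Ext^1_E(G^+,L)\to\Ext^1_E(G,L)$ is surjective. So there is an extension $F^+$ of $G^+$ by $L$ which contains $F$ with finite colength. In the second case it is pure. In the first case it is pure if its component in $\Ext^1_E(\O/(u,y^n),L)$ is general. Moreover $\H^1(F^+\otimes L^{-1})=0$.

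Both properties are open, so they hold for the general member of $\fE(Z',\pi^+)$, respectively $\fE(Z'^+,\pi)$. On this open subset, the map to $\fC_\ue$ has fibres of dimension at most $\chi(F^+\otimes L^{-1})$. By \eqref{eq:dimE}, the closure $Z^+$ of its image has dimension $\delta(m)$. Lemma~\ref{lem:degrees} gives $d(Z^+)$.
\end{proof}

\subsection{Positive sheaves}
Call a pure sheaf \emph{positive} if it has no quotient which is a torsion-free sheaf of negative degree on some $C_i$. This is an open condition, by the properness of Quot schemes and Grothendieck's boundedness lemma. It passes to pure quotients, and to pure sheaves containing the given one with finite colength. Let $\fC^+_\ue\subset\fC_\ue$ be the locus of positive sheaves.

\begin{proposition}\label{prop:positive}
The map $d$ is a bijection $\Top(\fC^+_\ue)\to\mathcal D_\ue$.
\end{proposition}

\begin{proof}
It takes values in $\mathcal D_\ue$ by \eqref{eq:chain}, and it is injective by Corollary~\ref{cor:injective}. By Lemma~\ref{lem:modify}, its image is stable under adding generators. It remains to show that the image contains $0$.

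Put $\mathcal A=\mathcal End(F_\ue)$. The sheaves locally isomorphic to $F_\ue$ are the sheaves $P\otimes_{\mathcal A}F_\ue$, with $P$ a locally free $\mathcal A$-module of rank one. Since $\H^2(\mathcal A)=0$, they form a smooth stack of dimension $-\chi(\mathcal A)$. For effective divisors $E'\leqslant E''$ we have
$$\mathcal Hom(\O_{E''},\O_{E'})=\O_{E'},\qquad\mathcal Hom(\O_{E'},\O_{E''})=\O_{E'}(E'-E''),$$
and the two Euler characteristics add up to $-E'\cdot E''$. Hence $-\chi(\mathcal A)=\delta(m)$.

The sheaves $G_{i,j}(P\otimes_{\mathcal A}F_\ue)=P\otimes_{\mathcal A}G_{i,j}(F_\ue)$ vary in flat families, and $G_{i,j}(F_\ue)$ is free. So $d=0$ on the connected component through $F_\ue$. Finally, $F_\ue$ is positive because it is globally generated.
\end{proof}

For a constructible class $\mathfrak Z$ of pure sheaves, let $\mathsf Z(\mathfrak Z)=\sum\#\Top(\mathfrak Z_{m,\chi})\,z^mq^\chi$, where $\mathfrak Z_{m,\chi}$ is the part with cycle $D_m$ and Euler characteristic $\chi$. Put $(q)_n=\prod_{a=1}^n(1-q^a)$. For the class $\fC^+$ of all positive sheaves, Proposition~\ref{prop:positive} and Corollary~\ref{cor:injective} give the first equality in
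\begin{equation}\label{eq:hua}
\mathsf Z(\fC^+)=\sum_\ue\prod_{k\geqslant1}\frac{z^{e_k}q^{\langle e_k,e_k\rangle}}{\prod_i(q)_{e_{k,i}-e_{k+1,i}}}
=\Exp\Big(\frac q{1-q}\sum_{m\neq0}A_{Q,m}(q^{-1})z^m\Big).
\end{equation}
The second equality is Hua's formula \cite{Hua}, written in the variable $q^{-1}$. Here $\Exp$ is the plethystic exponential of $\Z((q))[[z]]$.

\subsection{Semistable sheaves}
The slope of $F\in\fC(m)$ is $\chi(F)/(H\cdot D_m)$. Let $\fC^\mu$ be the class of semistable sheaves of slope $\mu$, together with $0$.

\begin{proposition}\label{prop:semistable}
We have $\mathsf Z(\fC^\mu)=\prod(1-z^mq^\chi)^{-A_{Q,m}(1)}$. The product is over the pairs $(m,\chi)$ with $m\neq0$ and $\chi=\mu\,H\cdot D_m$.
\end{proposition}

\begin{proof}
Define integers $\Omega_{m,\chi}$ by $\mathsf Z(\fC^\mu)=\prod(1-z^mq^\chi)^{-\Omega_{m,\chi}}$. Tensoring by $\O(H)$ shows that $\Omega_{m,\chi}$ is periodic in $\chi$. So it is enough to compute it for $\chi\gg0$.

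Let $F'\in\fC(m')$ and $F''\in\fC(m'')$ satisfy $\Hom(F',F'')=0$. Then $\Ext^2(F'',F')=0$, and
$$-\chi(F'',F')=D_{m'}\cdot D_{m''}=\delta(m'+m'')-\delta(m')-\delta(m'').$$
Hence a Harder--Narasimhan stratum is an iterated vector bundle stack over the product of the corresponding semistable stacks, and its set $\Top$ is the product of theirs.

Fix $\mu_0\geqslant\max_i\chi(\O_{C_i})/(H\cdot C_i)$. Let $F'\subset F$ be the part of the Harder--Narasimhan filtration with slopes $>\mu_0$. If $F$ is not positive, it has a semistable quotient of negative degree on some $C_i$. This quotient has slope $<\mu_0$, so it is a quotient of $F/F'$. Thus $F$ is positive if and only if $F/F'$ is. Therefore
$$\mathsf Z(\fC^+)=\mathsf Z(\fC^+_{\leqslant\mu_0})\prod_{\mu>\mu_0}\mathsf Z(\fC^\mu),$$
where $\fC^+_{\leqslant\mu_0}$ consists of the positive sheaves with all slopes $\leqslant\mu_0$. In this class $\chi$ is bounded above and below for fixed $m$. So each coefficient of $z^m$ in $\mathsf Z(\fC^+_{\leqslant\mu_0})$, and hence in its plethystic logarithm, is a Laurent polynomial in $q$. By \eqref{eq:hua}, the series
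$$\sum_{\chi>\mu_0H\cdot D_m}\Omega_{m,\chi}\,q^\chi-\frac{q\,A_{Q,m}(q^{-1})}{1-q}$$
is a Laurent polynomial. Thus $\Omega_{m,\chi}=A_{Q,m}(1)$ for $\chi\gg0$.
\end{proof}

%=====================================================================
\section{The support morphism and tautological bundles.}
%=====================================================================

\subsection{The differential of the support morphism}
The following description is standard, see for instance \cite{DM}.

\begin{lemma}\label{lem:dh}
Let $F\in M(\chi)$ and $h(F)=D'$. Up to sign, the differential
$$dh\colon\Ext^1(F,F)\to\H^0(\O_{D'}(D'))=\H^0(\omega_{D'})$$
is Serre dual to the map $\H^1(\O_{D'})\to\Ext^1(F,F)$ given by $\alpha\mapsto\alpha\cdot\mathrm{id}_F$. The image of the latter map is isotropic. In particular $dh$ has rank at most $N$.
\end{lemma}

\begin{proof}
Locally, $F$ is the cokernel of a square matrix $\Phi$, and a tangent vector $\xi$ is given by a matrix $\dot\Phi$. The section $dh(\xi)$ of $\O(D')/\O$ is the polar part of $\mathrm{tr}(\Phi^{-1}\dot\Phi)$. This is also the trace of $\xi$ with supports in $D'$, and the construction is $\O_{D'}$-linear. Hence $\int_S\mathrm{tr}(\alpha\xi)=\pm\int_{D'}\alpha\,dh(\xi)$. The image is isotropic because $\H^2(\O_{D'})=0$.
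\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:components}]
As $\chi$ is prime to $H\cdot D$, no pair $(m',\chi')$ with $0<m'<m$ has the slope of $(m,\chi)$. The semistable stack is a $\mathbb G_m$-gerbe over $M_D(\chi)$, and $N=\delta(m)+1$. By Lemma~\ref{lem:dim} and Proposition~\ref{prop:semistable}, the variety $M_D(\chi)$ has dimension at most $N$ and has $A_{Q,m}(1)$ components of dimension $N$. By Lemma~\ref{lem:dh}, the image of $h$ has dimension at most $N$. So every component of a fibre has dimension at least $2N-N=N$.
\end{proof}

From now on $D$ satisfies the hypothesis of Theorem~\ref{thm:main}, and $M=M(1)$. The fibre $M_D$ is nonempty, because $h$ is proper and its fibres over integral curves are nonempty. Since $\dim M_D=N$, the image of $h$ has dimension $N$ at $D$. The tangent space of $\Div(S)$ at $D$ has dimension $h^1(\O_D)=N$. So $D$ has a smooth connected Zariski neighbourhood $B$ of dimension $N$, over which $h$ is surjective. The general fibre is irreducible by Theorem~\ref{thm:components}, and Lagrangian by Lemma~\ref{lem:dh}. Thus $h$ is a projective Lagrangian fibration over $B$.

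\subsection{Tautological bundles}
Since $\chi=1$, there is a universal sheaf $\calF$ on $S\times M$. For each $i$, choose a point $p_i\in C_i$ which is smooth on $D_{\mathrm{red}}$, and a small disc $\Gamma_i$ in an algebraic curve transverse to $C_i$ at $p_i$. Let $U\subset B$ be a small ball around $D$, and let $\mathbf D\subset S\times U$ be the universal curve. Then $\mathbf D\cap(\Gamma_i\times U)$ is finite over $U$.

The equation of $\Gamma_i$ acts injectively on the pure sheaves parametrized by $M_U$. Hence
$$\calV_i=\mathrm{pr}_*\big(\calF|_{\Gamma_i\times M_U}\big)$$
is a holomorphic vector bundle of rank $m_i$ on $M_U$. Put $GL_m=\prod_iGL_{m_i}$. The bundles $\calV_i$ define a principal bundle $\mathbf E$ with group $GL_m/\mathbb G_m$, which does not depend on the choice of $\calF$. The ring of characteristic classes of this group is $\Lambda$, and $\kappa$ is given by the characteristic classes of $\mathbf E|_{M_D}$.

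\begin{proposition}\label{prop:lift}
For every holomorphic function $f$ on $U$, the Hamiltonian vector field $\xi$ of $h^*f$ lifts to an invariant holomorphic vector field on $\mathbf E$.
\end{proposition}

\begin{proof}
The obstruction is the contraction $\iota_\xi\at(\mathbf E)$ of the Atiyah class. Since $U$ is Stein, Serre duality identifies $\H^0(U,\Omega^1_U)$ with $\H^1(\mathbf D,\O)$. Let $\alpha$ correspond to $df$.

The sheaves in $M_U$ are simple, so there is an exact sequence
$$0\to\H^1(M_U,\O)\to\Ext^1_{S\times M_U}(\calF,\calF)\to\H^0(M_U,T_M).$$
The Kodaira--Spencer class $\iota_\xi\at(\calF)$ maps to $\xi$. By Lemma~\ref{lem:dh}, so does $\pm\alpha\cdot\mathrm{id}_\calF$. Hence
$$\iota_\xi\at(\calF)=(\pm\alpha+\beta)\cdot\mathrm{id}_\calF\qquad\text{for some }\beta\in\H^1(M_U,\O).$$
The space $\mathbf D\cap(\Gamma_i\times U)$ is Stein, so $\alpha$ restricts to zero on it. Restricting to $\Gamma_i\times M_U$ and pushing forward, we get $\iota_\xi\at(\calV_i)=\beta\cdot\mathrm{id}$, with the same $\beta$ for all $i$. Thus $\iota_\xi\at(\mathbf E)=0$.
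\end{proof}

%=====================================================================
\section{A Bott vanishing theorem for Lagrangian fibrations.}
%=====================================================================

In this section we prove Theorem~\ref{thm:bott}. Let $\sigma$ be the symplectic form of $X$, and put $\dim X=2N$. Let $b_1,\dots,b_N$ be the coordinates of $U$. Write $\partial_a$ for the coordinate vector fields on $U$, and $\xi_a$ for the Hamiltonian vector field of $h^*b_a$.

\subsection{Reminder on Hodge modules}
We use three known facts. All of them are explained in this setting in \cite{Schnell}.

First, Saito's decomposition theorem \cite{Saito} gives an isomorphism of filtered complexes of right $\mathcal D$-modules
$$(h_+\omega_X,F)\cong\bigoplus_{j=0}^{2N}(\mathcal P_j,F)[N-j].$$
Applying the de Rham functor, we get compatible direct sum decompositions, indexed by $j$, of
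$$\H^*(X_U,\C),\qquad\H^*(X_U,\Omega^{\geqslant p}),\qquad\H^*(X_U,\Omega^p).$$
In each case let $\P_j$ be the sum of the summands of index at most $j$. On $\H^*(X_U,\C)$ this is the perverse filtration.

Second, by Laumon's formula, the graded pieces of $\gr^Fh_+\omega_X$ are the complexes $Rh_*\mathcal K^k$, where
$$\mathcal K^k=\big[\Omega^{2N-k}\to\Omega^{2N-k+1}\otimes h^*T_U\to\cdots\to\Omega^{2N}\otimes h^*\Sym^kT_U\big]$$
is placed in degrees $-k,\dots,0$ and has differential $\sum_a(db_a\wedge)\otimes\partial_a$. The natural map from a graded module to its graded de Rham complex is induced here by the projection $\mathcal K^k\to\Omega^{2N-k}[k]$. The summands of $Rh_*\mathcal K^k$ of index $j>N$ are sheaves placed in positive degrees. Hence
\begin{equation}\label{eq:laumon}
\mathrm{Im}\big(\H^0(X_U,\mathcal K^k)\to\H^k(X_U,\Omega^{2N-k})\big)\subset\P_N .
\end{equation}

Third, we have Schnell's symplectic relative Hard Lefschetz theorem \cite{Schnell}. It implies that multiplication by $\sigma$ maps $\P_j\H^n(X_U,\Omega^p)$ to $\P_{j+1}\H^n(X_U,\Omega^{p+2})$, and induces isomorphisms
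\begin{equation}\label{eq:schnell}
\sigma^{N-p}\colon\gr^\P_j\H^n(X_U,\Omega^p)\xrightarrow{\ \cong\ }\gr^\P_{j+N-p}\H^n(X_U,\Omega^{2N-p}),\qquad p\leqslant N.
\end{equation}

\subsection{The symplectic star operator}
Identify $\Omega^p$ with $\bigwedge^pT_X$ using $\sigma$, and contract with $\sigma^N/N!$. This gives an isomorphism $*\colon\Omega^p\to\Omega^{2N-p}$. It satisfies
\begin{equation}\label{eq:star}
*(\iota_{\xi_a}\gamma)=\pm\,db_a\wedge*\gamma,
\end{equation}
with a sign which depends only on $p$.

\begin{lemma}\label{lem:star}
For $k\leqslant N$, the operator $*$ maps $\P_k\H^k(X_U,\Omega^k)$ onto $\P_N\H^k(X_U,\Omega^{2N-k})$.
\end{lemma}

\begin{proof}
For $p\equiv k$ mod $2$, put $W^p=\P_{(k+p)/2}\H^k(X_U,\Omega^p)$. By \eqref{eq:schnell} and the statement before it, we have $\sigma W^p\subset W^{p+2}$ and $\sigma^{N-p}W^p=W^{2N-p}$. So $\bigoplus_pW^p$ has a Lefschetz decomposition with respect to $\sigma$. By uniqueness, it is induced by the Lefschetz decomposition of the bundles $\Omega^p$. On each Lefschetz summand of $\Omega^k$, the operator $*$ is a nonzero constant multiple of $\sigma^{N-k}$, by Schur's lemma for the symplectic group. Hence $*W^k=W^{2N-k}$.
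\end{proof}

\subsection{Proof of Theorem~\ref{thm:bott}}
The fibre $X_b$ has dimension $N$, so we may assume that $k\leqslant N$. Let $c$ be an invariant polynomial of degree $k$ which defines a rational characteristic class $c(E)$. Let $\Theta$ be the curvature of a Chern connection on $E$, normalized so that $c(\Theta)$ represents $c(E)$. The closed $(k,k)$-form $c(\Theta)$ defines classes
$$\hat c\in\H^{2k}(X_U,\Omega^{\geqslant k}),\qquad\bar c\in\H^k(X_U,\Omega^k).$$

Since $\xi_a$ lifts to $E$, we have $\iota_{\xi_a}\Theta=\bar\partial\varphi_a$ for a smooth section $\varphi_a$ of the adjoint bundle. So $\Theta+\sum_a\varphi_a\partial_a$ is killed by the derivation $\bar\partial-\sum_a\iota_{\xi_a}\otimes\partial_a$. The same then holds for
$$c\Big(\Theta+\sum_a\varphi_a\partial_a\Big)=\sum_{r=0}^kc_r .$$
Here $c_r$ is a $(k-r,k-r)$-form with values in $h^*\Sym^rT_U$, and $c_0=c(\Theta)$. Apply $*$ to the holomorphic part of each $c_r$. By \eqref{eq:star}, after a choice of signs we get a Dolbeault cocycle of degree $0$ for $\mathcal K^k$, whose first component represents $*\bar c$. By \eqref{eq:laumon} we have $*\bar c\in\P_N$. By Lemma~\ref{lem:star} we conclude that $\bar c\in\P_k$.

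The exact sequence
$$\H^{2k}(X_U,\Omega^{\geqslant k+1})\to\H^{2k}(X_U,\Omega^{\geqslant k})\to\H^k(X_U,\Omega^k)$$
is a direct sum over $j$. So the components of $\hat c$ of index $j>k$ come from $\Omega^{\geqslant k+1}$. Restricting to the fibre, we obtain
$$c(E)|_{X_b}\in\P_k\H^{2k}(X_b,\C)+F^{k+1}\H^{2k}(X_b,\C).$$
The perverse filtration of $\H^{2k}(X_b)$ is a filtration by mixed Hodge substructures. As $X_b$ is projective, the quotient $\H^{2k}(X_b)/\P_k$ has weights at most $2k$. In such a mixed Hodge structure, a rational element of $F^{k+1}$ is zero. Hence $c(E)|_{X_b}\in\P_k$. \qed

%=====================================================================
\section{Restriction to a quiver variety.}
%=====================================================================

\subsection{Kac polynomials and the Vandermonde determinant}
Put $V=\bigoplus_iV_i$ with $V_i=\C^{m_i}$. Let $R$ be the space of representations of the double of $Q$ on $V$, and let $\boldsymbol\mu\colon R\to\mathfrak{gl}_m$ be the moment map. Fix a vertex $o\in I$.

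Consider the pairs $(x,V_\bullet)$, where $x\in R$ and $V_\bullet$ consists of a complete flag $V_{i,1}\subset V_{i,2}\subset\cdots$ in each $V_i$, subject to two conditions:
\begin{itemize}[leftmargin=8mm]
\item $\boldsymbol\mu(x)$ preserves the flags;
\item the line $\ell=V_{o,1}$ generates $V$ under $x$.
\end{itemize}
Let $\calX$ be their quotient by $GL_m$. The ordered eigenvalues of $\boldsymbol\mu(x)$ define a map from $\calX$ to the space $\mathfrak t_0$ of diagonal matrices of trace zero. We denote its fibres by $\calX_\tau$. The Chern classes $t_{i,a}=c_1(V_{i,a}/V_{i,a-1})$ are defined up to a common translation.

The family $\calX\to\mathfrak t_0$ is the standard family of quiver varieties for the quiver obtained by attaching to each vertex $i$ a leg with dimensions $m_i-1,\dots,1$. The stability condition is generic. It is given by strictly decreasing weights on the steps of each flag, with weight close to $\dim V-1$ on $\ell$ and close to $-1$ on all other steps. We use the following results.
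\begin{enumerate}[label=(\roman*),leftmargin=8mm]
\item The cohomology groups of the fibres $\calX_\tau$ form a constant local system on $\mathfrak t_0$, see Nakajima's appendix to \cite{CBVdB}, and \cite{HLRV}.
\item The ring $\H^*(\calX_0)$ is generated by the differences of the classes $t_{i,a}$. This is Kirwan surjectivity for quiver varieties \cite{MN}.
\item For generic $\tau$, reordering the eigenspaces gives isomorphisms $\calX_\tau\cong\calX_{w\tau}$ for $w\in\mathfrak S_m$. By (i) they define an action of $\mathfrak S_m$ on $\H^*(\calX_0)$, which permutes the $t_{i,a}$. Write
$$A_{Q,m}(q)=\sum_ka_kq^{N-k},\qquad\nu=\sum_i\binom{m_i}2 .$$
The sign-isotypic part of $\H^{2\nu+2k}(\calX_0)$ has dimension $a_k$. This is the Poincar\'e dual of the main theorem of \cite{HLRV} on Kac polynomials.
\end{enumerate}
Let $\Delta=\prod_i\prod_{a<a'}(t_{i,a}-t_{i,a'})$, and define
\begin{equation}\label{eq:J}
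J_{Q,m}=\{c\in\Lambda\;;\;c\,\Delta=0\text{ in }\H^*(\calX_0)\}.
\end{equation}
By (ii), the sign-isotypic part of $\H^*(\calX_0)$ is the image of $\Delta\Lambda$. Hence
\begin{equation}\label{eq:dimJ}
\dim(\Lambda/J_{Q,m})_k=a_k .
\end{equation}
This formula plays for us the role that tautological generation of the BPS Lie algebra plays in \cite{SV}; see also \cite{DH}.

We will apply the next lemma several times.

\begin{lemma}\label{lem:euler}
Let $Y$ be the zero locus of a section of a vector bundle $\mathcal E$ on a variety $W$. If $c\in\H^*(W)$ vanishes on $Y$, then $c\cdot\mathrm{eu}(\mathcal E)=0$.
\end{lemma}

\begin{proof}
The class $c$ vanishes on an open neighbourhood of $Y$, and the Euler class vanishes on $W\smallsetminus Y$. These two open sets cover $W$.
\end{proof}

\subsection{The framed variety}
Let $\calN$ be the quotient by $GL_m$ of the set of pairs $(x,v)\in R\times V_o$ such that $v$ generates $V$ and $\boldsymbol\mu(x)\in\Hom(V_o/\ell,\ell)$, where $\ell=\C v$. It is the Nakajima variety with a one-dimensional framing at $o$. It retracts onto its core $\calL$, the locus where $x$ is nilpotent \cite{Nak}.

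On $\calL$ we have $\boldsymbol\mu(x)=0$. Indeed, write $\boldsymbol\mu(x)=v\otimes v^*$. For every path $w$ we have $v^*(w(x)v)=\mathrm{tr}(w(x)\boldsymbol\mu(x))=0$, so $v^*=0$. Put
$$\epsilon=\mathrm{eu}\big(\Hom(\ell,V_o/\ell)\big)=\prod_{a>1}(t_{o,a}-t_{o,1}).$$

\begin{lemma}\label{lem:framed}
If $c\in\Lambda$ and $c\,\epsilon=0$ in $\H^*(\calL)$, then $c\in J_{Q,m}$.
\end{lemma}

\begin{proof}
We have $c\,\epsilon=0$ on $\calN$. On $\calX_0$, the moment map is a section of the bundle $\mathfrak n$ of nilradicals of the flags. The zero locus of the induced section of $\mathfrak n/\Hom(V_o/\ell,\ell)$ maps to $\calN$, so $c\,\epsilon$ vanishes on it. The Euler class of this quotient bundle is the polynomial $\pm\Delta/\epsilon$. By Lemma~\ref{lem:euler} we get $c\,\Delta=0$.
\end{proof}

\subsection{A family of stable sheaves}
Choose a line bundle $L_i$ on $C_i$ with $\chi(L_i)=0$. These are distinct stable sheaves of slope $0$ on $S$, and their Ext-quiver is the double of $Q$. Put $F_0=\bigoplus_iL_i\otimes V_i$, so that $\mathrm{Aut}(F_0)=GL_m$.

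We apply Davison's neighbourhood theorem \cite[Thm.~5.11]{D24}. \'Etale locally on the good moduli spaces, it identifies the stack of semistable sheaves of slope $0$ near $F_0$ with $[\boldsymbol\mu^{-1}(0)/GL_m]$ near $0$. Let $R^{\mathrm{nil}}\subset\boldsymbol\mu^{-1}(0)$ be the nilpotent locus. Taking central fibres, we identify $[R^{\mathrm{nil}}/GL_m]$ with the stack of semistable sheaves whose associated graded sheaf is $F_0$. In particular we get an equivariant flat family $(F_x)$ of sheaves over $R^{\mathrm{nil}}$.

The equivariant vector bundle $x\mapsto F_x|_{\Gamma_i}$ has fibre $V_i$ at $0$. The group is reductive, and $0$ is the only closed orbit in the affine variety $R^{\mathrm{nil}}$. So this identification extends to an equivariant trivialization
$$F_x|_{\Gamma_i}\cong V_i .$$

\begin{lemma}\label{lem:sub}
If $F'\subsetneq F_x$ and $\chi(F')=0$, then $\bigoplus_iF'|_{\Gamma_i}$ is a proper $x$-stable subspace of $V$.
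\end{lemma}

\begin{proof}
The sheaves $F'$ and $F_x/F'$ are semistable of slope $0$, and the latter is nonzero. So the subspace is proper. The Rees construction of $F'\subset F_x$ is a map $[\mathbb A^1/\mathbb G_m]\to[R^{\mathrm{nil}}/GL_m]$. Such a map is given by a cocharacter $\lambda$ for which $\lim_{t\to0}\lambda(t)x$ exists. The weight filtration of $\lambda$ on $V$ is therefore $x$-stable. It is the filtration obtained by pulling back the bundles $V_i$ to $[\mathbb A^1/\mathbb G_m]$, so it coincides with $F'|_{\Gamma_i}\subset F_x|_{\Gamma_i}$.
\end{proof}

\begin{proposition}\label{prop:kernel}
We have $\ker\kappa\subset J_{Q,m}$.
\end{proposition}

\begin{proof}
The group $GL_m$ acts freely on the pairs $(x,v)$, so the family $(F_x)$ descends to $\calL$. Choose coordinates $(u,y)$ at $p_o$ with $\Gamma_o=\{u=0\}$ and $C_o=\{y=0\}$. Then $y$ is a nilpotent endomorphism of the bundle $V_o=F_x/uF_x$. Let $Y\subset\calL$ be the reduced locus where $y\ell=0$. Since $y$ is nilpotent, $Y$ is the zero locus of the section of $\Hom(\ell,V_o/\ell)$ induced by $y$.

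For $(x,v)\in Y$, let $F^+\supset F_x$ be the sheaf generated near $p_o$ by $F_x$ and $u^{-1}\tilde v$, where $\tilde v$ is a local section lifting $v$. It is pure, and $F^+/F_x=\ell\otimes\O_{p_o}$. So the sheaves $F^+$ form a flat family over $Y$, with cycle $D$ and Euler characteristic $1$.

We claim that $F^+$ is stable. Let $F''\subset F^+$ be a subsheaf whose cycle is smaller than $D$, and put $F'=F''\cap F_x$. We must show that $\chi(F'')\leqslant0$. We have $\chi(F')\leqslant0$, and $F''/F'$ has length at most one. If $\chi(F'')>0$, then $\chi(F')=0$ and $F''$ contains $u^{-1}\tilde v$ for some lift $\tilde v$ of $v$. Then $\tilde v\in F'$, so $v\in F'|_{\Gamma_o}$. This contradicts Lemma~\ref{lem:sub}, because $v$ generates $V$.

We obtain a morphism $\phi\colon Y\to M_D$. We have $F^+|_{\Gamma_i}=V_i$ for $i\neq o$, and there is an exact sequence of vector bundles on $Y$
$$0\to\ell\to V_o\to F^+|_{\Gamma_o}\to\ell\to0 .$$
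So $F^+|_{\Gamma_i}$ and $V_i$ have the same Chern classes for all $i$. The family $F^+$ differs from the pullback of $\calF$ by a line bundle on $Y$. Hence $\phi^*\kappa(c)=c|_Y$ for every $c\in\Lambda$.

If $\kappa(c)=0$, then Lemma~\ref{lem:euler} gives $c\,\epsilon=0$ in $\H^*(\calL)$. By Lemma~\ref{lem:framed} we have $c\in J_{Q,m}$.
\end{proof}

%=====================================================================
\section{Proof of the purity theorem.}
%=====================================================================

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:lift} and Theorem~\ref{thm:bott}, we have $\kappa(\Lambda_k)\subset\P_k\H^{2k}(M_D)$. With Proposition~\ref{prop:kernel} and \eqref{eq:dimJ}, this gives
\begin{equation}\label{eq:ineq}
\dim\P_k\H^{2k}(M_D)\geqslant\dim\kappa(\Lambda_k)\geqslant\dim(\Lambda/J_{Q,m})_k=a_k .
\end{equation}
On the stalk at $D$, the relative Hard Lefschetz theorem gives isomorphisms
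$$\gr^\P_j\H^n(M_D)\cong\gr^\P_{2N-j}\H^{n+2N-2j}(M_D).$$
The cohomology of $M_D$ vanishes above degree $2N$. Hence $\P_{k-1}\H^{2k}(M_D)=0$, and
$$\P_k\H^{2k}(M_D)\cong\gr^\P_{2N-k}\H^{2N}(M_D).$$
Summing over $k$ and using Theorem~\ref{thm:components}, we obtain
$$\sum_k\dim\P_k\H^{2k}(M_D)\leqslant\dim\H^{2N}(M_D)=A_{Q,m}(1)=\sum_ka_k .$$
So this inequality and all those in \eqref{eq:ineq} are equalities. This proves (a) and (b). \qed

\subsection{Proof of Corollary~\ref{cor:ring}}
Let $\tau\in\mathfrak t_0$ be a generic central element, and let $\mathcal M_\tau=\boldsymbol\mu^{-1}(\tau)/GL_m$ be the quiver variety. As $m$ is indivisible, all points of $\boldsymbol\mu^{-1}(\tau)$ are simple representations. So the zero locus of the section $\boldsymbol\mu-\tau$ of $\mathfrak n$ on $\calX_\tau$ is the full flag bundle over $\mathcal M_\tau$. By Lemma~\ref{lem:euler} and (i), the kernel of $\Lambda\to\H^*(\mathcal M_\tau)$ is contained in $J_{Q,m}$.

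By \cite{CBVdB}, the variety $\mathcal M_\tau$ has no odd cohomology and $\dim\H^{2k}(\mathcal M_\tau)=a_k$. Comparing with \eqref{eq:dimJ}, we get $\H^*(\mathcal M_\tau)\cong\Lambda/J_{Q,m}$. The corollary now follows from Theorem~\ref{thm:main}(b). \qed

\end{document}
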